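\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmks}{Remarks}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\IC}{{\mathbf{IC}}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Hard Lefschetz for hyperbolic localization]{Hard Lefschetz and a canonical decomposition for hyperbolic localization}
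\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braden proved that hyperbolic localization takes the intersection cohomology sheaf of a normal $\G_m$-variety to a sum of shifted intersection cohomology sheaves. We show that the decomposition can be made canonical, and that it is accompanied by a hard Lefschetz theorem. The variety and its fixed locus are arbitrary, and in characteristic zero so is the semisimple equivariant perverse sheaf. For Hodge modules we also prove Hodge--Riemann relations. For complex tori of higher rank, hard Lefschetz and the Hodge--Riemann relations hold in every real direction, rational or not.
\end{abstract}

\maketitle
\renewcommand\thesubsection{\arabic{subsection}}

\subsection{Introduction}
Suppose that $T=\G_m$ acts on a variety $X$, not necessarily normal, over an algebraically closed field $k$. Let $F=X^T$, and let $X^+$ be the attractor, that is, the scheme of equivariant maps $\A^1\to X$ \cite{DG,Ri}. The repeller $X^-$ is the attractor of the opposite action. There are a closed embedding $f\colon F\to X^+$ and a map $g\colon X^+\to X$, whose composite is the inclusion $i\colon F\to X$. Put
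\[\Phi S=f^!g^*S,\qquad \Psi S=f^*g^!S.\]
The first functor is Braden's hyperbolic localization $S^{!*}$. The second is its Verdier dual. On equivariant complexes it is also the hyperbolic localization for the opposite action \cite[Theorem 1]{Br}.

The coefficient field $K$ is either $\ol{\Q}_\ell$, with $\ell$ invertible in $k$, or, if $k=\C$ and we use the classical topology, any field of characteristic zero. Tate twists are trivialized. If $k$ has characteristic zero, an \emph{admissible} perverse sheaf is just a semisimple one. In positive characteristic we use the admissible semisimple perverse sheaves of \cite[\S3.3]{SZ}. They include $\IC(X)$, and over $\ol{\F}_q$ they include all semisimple perverse sheaves defined over a finite field.

Braden's main theorem \cite[Theorem 2]{Br} says that $\Phi\,\IC(X)$ is isomorphic to a sum of shifted intersection cohomology sheaves, for $X$ normal and $k=\C$ or $\ol{\F}_q$. His proof shows that $\Phi$ preserves purity. The isomorphism on which it rests has since been extended to non-normal spaces \cite{DG,Ri} and to stacks \cite{De}. Purity shows that a decomposition exists, but it does not single one out. Nor does it provide the Lefschetz isomorphisms and the polarizing forms that accompany the decomposition theorem for a projective map. We supply all three.

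The smooth case suggests what to expect. Let $S=K_X[\dim X]$, and consider a component of $F$ with normal bundle $N_+\oplus N_-$. There $\Phi S$ lies in perverse degree $j=\operatorname{rk}N_+-\operatorname{rk}N_-$, and $\Psi S$ lies in degree $-j$. They are related by the ratio $e(N_+)/e(N_-)$ of equivariant Euler classes.

This ratio has a meaning in general. Let $\cD_T$ be the equivariant derived category \cite{BL}, and write $H^\bullet(BT)=K[u]$, where $u$ is the Euler class of the line of weight $-1$. Let $\cD_T(F)[u^{-1}]$ have the same objects as $\cD_T(F)$, with morphisms the degree zero elements of $\Hom^\bullet(M,N)[u^{-1}]$. For $S\in\cD_T(X)$, the transformations $f^!\to f^*$ and $i^!\to i^*$ give
\[\Phi S\longrightarrow i^*S\longleftarrow i^!S\longrightarrow \Psi S.\]
The cones of these maps come from $X^+\setminus F$ or $X\setminus F$, where $u$ is nilpotent. So we obtain a natural isomorphism
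\[\rho\colon \Phi S\to\Psi S\quad\text{in }\cD_T(F)[u^{-1}].\]

Let $r\colon F\times BT\to F$ be the projection. For $M\in \cD_T(F)$ put
\[\cH(M)=\bigoplus_j\pH^j(r_*M),\qquad \cE(M)=\cH(M)/(u-1)\cH(M).\]
Thus $\cH(M)$ is a graded $K[u]$-module in perverse sheaves on $F$. If $F$ is a point it is equivariant cohomology. We filter the perverse sheaf $\cE(M)$ by the images of $\cH^{\le j}(M)$. Using $\rho$, identify $\cE(\Phi S)$ and $\cE(\Psi S)$ with one object $\cE$, and call the two filtrations $W$ and $W'$. Finally, put
\[P_j=\pH^j(\Phi S),\qquad P'_j=\pH^j(\Psi S).\]

\begin{thm}\label{main}
Let $S$ be an admissible $T$-equivariant perverse sheaf on $X$.

\textup{(a)} Each $P_j$ is semisimple, and there is a canonical isomorphism
\[S^{!*}=\Phi S\cong\bigoplus_j P_j[-j]\]
in $\cD_T(F)$. It is functorial in $S$ and compatible with restriction to invariant open sets. The same holds for $\Psi$.

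\textup{(b) (Hard Lefschetz.)} We have $\Gr^W_j\cE=P_j$ and $\Gr^{W'}_j\cE=P'_j$, and
\[\cE=W_j\oplus W'_{-j-1}\quad\text{for all }j.\]
Hence $\rho$ induces isomorphisms $h_j\colon P_j\cong W_j\cap W'_{-j}\cong P'_{-j}$.
\end{thm}

A self-duality $Q\colon S\cong\D S$ identifies $\Psi S$ with $\D\Phi S$, and so turns $h_j$ into a pairing on $P_j$.

\begin{thm}[Hodge--Riemann relations]\label{HR}
Let $k=\C$, and suppose that the equivariant perverse sheaf $S$ underlies a pure Hodge module of weight $w$ with polarization $Q$. Then $\epsilon h_j$ is a polarization of the Hodge module $P_j$, of weight $w+j$. The sign $\epsilon=\pm1$ depends only on $w$ and $j$.
\end{thm}

A $\C^\times$-action is a flow with integral exponents. Our third result removes the integrality. Let a complex torus $A$ act on $X$, let $K=\R$ or $\C$, and take any $\lambda\in\mathfrak a=X_*(A)\otimes\R$. After replacing $A$ by a subtorus, no non-trivial character vanishes on $\lambda$. The cocharacters near the ray of $\lambda$ then have the same fixed locus $F=X^A$ and the same attractor, so they define the same $\Phi$ and $\Psi$.

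Identify $\Lambda=H^\bullet(BA)$ with the polynomial functions on $\mathfrak a$, in such a way that restriction to a cocharacter $\nu$ sends $\varphi$ to $\varphi(u\nu)$. Define the $\Lambda$-modules $\cH_A(M)$ as above. The isomorphism $\rho$ exists once the non-trivial characters are inverted. Evaluating at $\lambda$, in place of $u=1$, we again obtain $\cE$, $W$ and $W'$.

\begin{thm}\label{real}
For every $\lambda$ and every semisimple $A$-equivariant perverse sheaf $S$, the conclusion of Theorem \ref{main}\textup{(b)} holds. If $S$ comes from a polarized Hodge module, then $\epsilon h_j$ is a real polarization of $P_j$.
\end{thm}

\begin{rmks}
(1) Braden allows weakly equivariant sheaves, whose pullback by the action map is $L\boxtimes S$ for a local system $L$ on $T$. For such $S$ we get $K_T\boxtimes\Phi S\cong L\boxtimes\Phi S$. So if $S$ is perverse, either it is equivariant or $\Phi S=0$.

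(2) For a purely attracting or repelling action, Theorems \ref{main}(b) and \ref{HR} amount to Lefschetz theory on $(X\setminus F)/T$. This is the ``fundamental example'' of Bernstein and Lunts \cite[Chapter 14]{BL}. It has been applied, together with hyperbolic restriction, to Jantzen filtrations in \cite{FH,Dr}. Williamson \cite{Wi} proved its analogue for Soergel bimodules in all real dominant directions, and our formulation follows his. Karu's theorem \cite{Ka} covers irrational attracting directions for toric varieties. When both $X^+$ and $X^-$ are larger than $F$, the quotient $(X\setminus F)/T$ is in general not even separated.

(3) Let $S=\IC(X)$ and let $F$ be a point. Then $h_j$ is the equivariant intersection form on $\HH^\bullet_{T,c}(X^+,S)$, restricted to the classes of degree $j$ that are orthogonal to all classes of lower degree. A linear action determines the sign: with the usual orientations, $h_j$ is $(-1)^m$-definite on real classes of type $(m,m)$.

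For example, let $X$ be the cone $xy=zw$, with weights $a,-b,c,-d$ on $x,y,z,w$, where $a,b,c,d>0$ and $a+d=b+c$. Localization on a small resolution shows that $P_{-1}$ and $P_1$ are lines, with
\[h_{-1}=-\frac{a+d}{bd},\qquad h_1=\frac{ac}{a+d}.\]
If we keep $X^+$ but evaluate at a point with $a+d=0$, hard Lefschetz fails. So the direction of evaluation must be tied to the direction defining $X^+$.

(4) The proof of Theorem \ref{main} uses only the decomposition and relative hard Lefschetz theorems. A Radon transform in the attracting directions makes the action repelling, much as a Fourier transform reverses an arrow of a quiver. We expect that over $\C$ the bare semisimplicity in (a) can also be obtained by running Braden's argument with mixed twistor modules. The essential new points are the canonical splitting, part (b), and Theorems \ref{HR} and \ref{real}. We do not treat non-admissible sheaves in positive characteristic.
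\end{rmks}

We end with two applications. Kirwan \cite{Ki} expressed the intersection cohomology of a projective $T$-variety in terms of its fixed locus, by an isomorphism that depends on choices. They can be removed, by a normalization like the one that McDuff and Tolman \cite{MT} use for manifolds.

\begin{cor}\label{kirwan}
Let $X$ be a closed invariant subvariety of a projective space with a linear action, and let $S$ be as in Theorem \ref{main}. There is a canonical isomorphism $\HH^m(X,S)\cong\bigoplus_j\HH^{m-j}(F,P_j)$.
\end{cor}

Next let $X$ be affine. Then $F$ is closed in $Y=X/\!/T$, and the two quotients $Y^\pm=(X\setminus X^\mp)/T$ are projective over $Y$. Each $P_j$ with $j\neq0$ is accounted for by one side of this flip.

\begin{cor}\label{flip}
Let $X\ne X^-$ be an irreducible affine $T$-variety over $\C$, and let $S=\IC(X)$. In the decomposition theorem for $\IC(Y^+)$ and the map $Y^+\to Y$, the summands supported in $F$ add up to
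\[\bigoplus_{j>0}P_j\otimes H^\bullet(\PP^{j-1})[j-1].\]
\end{cor}

\subsection{Reduction to the linear case}\label{reduction}
We use the following properties of admissible perverse sheaves; see \cite{BBD,Sab,Mo}, \cite[Theorem 2.1.2]{dC} and \cite[\S3.3]{SZ}. They are semisimple, and they are preserved by direct sums and summands, intermediate extension, and shifted smooth pullback. If $p$ is projective with relatively ample class $\eta$, and $S$ is admissible, then each $\pH^m(p_*S)$ is admissible and
\[\eta^m\colon\pH^{-m}(p_*S)\xrightarrow{\ \sim\ }\pH^m(p_*S)\qquad(m\ge0).\]
It follows that admissibility descends along a $\G_m$-bundle: take the intermediate extension to the associated $\PP^1$-bundle and push forward.

Since $T$ is connected, equivariant perverse sheaves form a full subcategory of all perverse sheaves, closed under subquotients. On $F$ it is the whole category, and we identify $P$ with $r^*P$. For $M\in\cD_T(F)$ there is a Gysin sequence
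\begin{equation}\label{gysin}
\cdots\to\pH^{j-1}(M)\to\cH^{j-2}(M)\xrightarrow{u}\cH^j(M)\to\pH^j(M)\to\cdots.
\end{equation}
In particular $u$ is bijective in high degrees. Suppose that $u$ is injective on $\cH(M)$. Then $\Gr_j\cE(M)=\pH^j(M)$. A count of lengths shows that the spectral sequence $\pH^\bullet(M)\otimes K[u]\Rightarrow\cH(M)$ degenerates. So the $j$th step of the filtration is $\cE(\tau_{\le j}M)$, where $\tau$ denotes perverse truncation.

Write $L=\cH(\Phi S)$ and $L'=\cH(\Psi S)$. We say that $S$ has \emph{property} (L) if $L$ and $L'$ are semisimple in each degree, $u$ is injective on both, and $\cE=W_j\oplus W'_{-j-1}$ for all $j$. Identify $L[u^{-1}]$ with $L'[u^{-1}]$ by $\rho$. Given the injectivity of $u$, the last condition says that
\begin{equation}\label{lattices}
L=\bigoplus_j\Pi_j\otimes K[u],\qquad L'=\bigoplus_j u^{-j}\Pi_j\otimes K[u]
\end{equation}
for subobjects $\Pi_j\subset L^j$. These correspond to $W_j\cap W'_{-j}$, and $\Pi_j\cong P_j$.

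\begin{lemma}\label{local}
It suffices to prove property \textup{(L)} for admissible sheaves, and Theorems \ref{HR} and \ref{real}, when $X$ is a linear representation.
\end{lemma}

\begin{proof}
A variety with a torus action has an equivariant \'etale covering by affine varieties $U$ \cite[Theorem 4.1]{AHR}. For these, $U^T=U\times_XF$ and $U^+=U^T\times_FX^+$ \cite[Lemmas 1.10, 1.11]{Ri}. So $\Phi$, $\Psi$ and $\rho$ commute with pullback to $U$. By base change they also commute with pushforward along a closed equivariant embedding of $U$ in a representation.

The assertions are \'etale local on $F$. For semisimplicity, note that $P$ is a sum of intersection cohomology sheaves exactly when $\pH^0(i_Z^!P)\to\pH^0(i_Z^*P)$ is invertible for every closed embedding $i_Z$. Note also that a representation in characteristic zero is semisimple if its restriction to a subgroup of finite index is. Being a polarization is a pointwise condition on the generic variations of Hodge structure of the summands.
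\end{proof}

In the linear case we write $X=F\times V_-\times V_+$, according to the signs of the weights. We will use the contraction isomorphisms \cite[\S3]{Br}: if $\pi$ is the projection of $F\times V_+$ or $F\times V_-$ to $F$, with zero section $s$, then $\pi_*\cong s^*$ and $s^!\cong\pi_!$ on equivariant complexes.

\subsection{Comparing hyperbolic and ordinary restriction}\label{compare}
We begin with the case $V_+=0$, following the argument of \cite[Chapter 14]{BL}. Here $\Phi=i^*$, $\Psi=i^!$, and $\rho$ is inverse to $i^!\to i^*$.

\begin{prop}\label{repel}
If $V_+=0$, every admissible equivariant perverse sheaf has property \textup{(L)}.
\end{prop}

\begin{proof}
Let the weights of $V=V_-$ be $-a_1,\dots,-a_n$, and let $a$ be a common multiple of the $a_s$. The finite map $(x_s)\mapsto(x_s^{a/a_s})$ is equivariant if its target has all weights $-a$. Pushing $S$ forward along it does not change $i^!S\to i^*S$. The group $\mu_a$ now acts trivially on $X$, so it acts on $S$. The non-trivial isotypic summands are killed by $i^*$ and $i^!$, because $T$ is connected. We replace $S$ by its invariants and $T$ by $T/\mu_a$, which multiplies $u$ by $a$. Thus we can assume that all weights of $V$ are $-1$.

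For summands supported on $F$ the claim is clear. Discarding them, we have $\pH^j(i^*S)=0$ for $j\ge0$ and $\pH^j(i^!S)=0$ for $j\le0$. On $F\times(V\setminus0)$, the sheaf $S$ is the pullback of $\ol S[1]$, for an admissible $\ol S$ on $F\times\PP(V)$. Let $p\colon F\times\PP(V)\to F$ be the projection, and put $N^j=\pH^{j+1}(p_*\ol S)$. Contraction gives a triangle $r_*i^!S\to r_*i^*S\to p_*\ol S[1]$, and hence an exact sequence
\[\cdots\to L'^j\to L^j\to N^j\to L'^{j+1}\to\cdots.\]
On $N$ the class $u$ acts as $c_1(\mathcal O(1))$, so it satisfies hard Lefschetz about degree $-1$.

Since $L'^j=0$ for $j\le0$, we have $L^j=N^j$ for $j<0$. These degrees generate $N$, so $0\to L'\to L\to N\to0$ is exact. By (\ref{gysin}), the map $u\colon L^{j-2}\to L^j$ is surjective for $j\ge0$ and injective for $j\geq1$. It is injective for $j\le0$ too, since this holds in $N$. In particular $L$ and $L'$ are semisimple in each degree.

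For $j<0$ let $\Pi_j\subset N^j=L^j$ be the primitive part, that is, the kernel of $u^{-j}$ in $N$. The Lefschetz decomposition of $N$ gives the first equality of (\ref{lattices}) in negative degrees, and hence in all degrees. The second follows from $L'=\ker(L\to N)$.
\end{proof}

Now let $V_+$ be arbitrary, of dimension $d$. Put
\[\check X=F\times V_-\times V_+^*\times\A^1,\]
with trivial action on $\A^1$. This representation has no positive weights, and its fixed locus is $\check F=F\times\A^1$. Let $z\colon F\to\check F$ be the zero section. Let $e$ be the Euler class of $V_+^*$, a positive multiple of $u^d$. Call a perverse sheaf on $\check F$ \emph{negligible} if all of its simple constituents are shifted pullbacks from $F$. Objects of the form $z_*P$ have no negligible constituents.

\begin{prop}\label{radon}
For each admissible equivariant $S$ on $X$ there is an admissible equivariant $\check S$ on $\check X$ such that
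\[\cH(\Phi\check S)=z_*L[d]\oplus C,\qquad\cH(\Psi\check S)=z_*L'[-d]\oplus C',\]
with $C$ and $C'$ negligible. On the first summands $\rho_{\check S}=\pm e^{-1}\rho_S$, with a sign depending only on $d$. Consequently $S$ has property \textup{(L)}, $z_*P_j(S)$ is a summand of $P_{j-d}(\check S)$, and on this summand
\begin{equation}\label{hh}
h_{j-d}(\check S)=\pm (e|_{u=1})^{-1}\,h_j(S).
\end{equation}
\end{prop}

\begin{proof}
We use a form of the Radon transform \cite{Bry}. Embed $X$ in $\hat X=F\times V_-\times\PP(V_+\oplus k)$ by $y\mapsto[y:1]$. Let
\[Z\subset F\times V_-\times\PP(V_+\oplus k)\times V_+^*\times\A^1\]
be defined by $\theta(y)+st=0$, where $[y:s]$, $\theta$, $t$ are the last three coordinates. The projection $p_1\colon Z\to\hat X$ is a vector bundle of rank $d$, and $p_2\colon Z\to\check X$ is projective. So the functor $RN=p_{2*}p_1^*N[d]$ commutes with duality.

Let $\hat S$ be the intermediate extension of $S$ to $\hat X$. Define $\check S$ to be the primitive part of $\pH^0(R\hat S)$ for the hyperplane class. The complement of $Z$ is affine over $\check X$. By Artin vanishing, $\pH^m(R\hat S)$ therefore agrees for $m<0$ with the corresponding direct image from the whole product, so it is pulled back from $F\times V_-$. By relative hard Lefschetz the same is true for $m>0$, and for the non-primitive part of $\pH^0$.

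We now work in the quotient of the category of perverse sheaves on $\check F$ by the negligible ones. This does not change the morphisms between objects without negligible constituents. By the last paragraph, the maps $R\hat S\leftarrow\tau_{\le0}R\hat S\to\check S$ become isomorphisms there after applying $\cH\Phi$ or $\cH\Psi$.

The variety $p_2^{-1}(\check F)$ is given by $st=0$. Its open part $s\ne0$ is $F\times V_+=X^+$, which lies over $z(F)$. Its closed part $s=0$ is $F\times\PP(V_+)\times\A^1$. So proper base change and contraction give a morphism
\[\alpha\colon z_*\Phi(N|_X)[d]\to\Phi RN,\]
natural in $N\in\cD_T(\hat X)$, whose cone is pulled back from $F$. The dual of $\alpha$ for $\D N$ is a natural morphism
\[\beta\colon\Psi RN\to z_*\Psi(N|_X)[-d]\]
with the same property. Take $N=\hat S$. Since $\cH(\Phi\check S)$ and $\cH(\Psi\check S)$ are semisimple by Proposition \ref{repel}, we obtain the two decompositions.

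It remains to show that $\beta\rho\alpha=\pm e^{-1}\rho$. Both sides are natural in $N$. The morphism $N\to i_*i^*N$ becomes invertible after applying $\Phi$ or $\Psi$ on $X$ and inverting $u$. So we can assume that $N=i_*M$. Then $RN=M\boxtimes K[d]$, supported on $F\times V_+^*\times0$. The map $\alpha$ is the identity, $\beta$ is the Thom isomorphism up to sign, and $\Psi RN\to\Phi RN$ is multiplication by $e$. As $\rho_N$ is the identity, this proves the formula.

Finally, the conditions in (L) pass from $\check S$ to the first summands. There $W_{j-d}$ and $W'_{d-j-1}$ for $\check S$ become $W_j$ and $W'_{-j-1}$ for $S$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By Lemma \ref{local} and Proposition \ref{radon}, $S$ has property (L) for any $X$. This proves (b), and the semisimplicity of $P_j$ and $P'_j$. We now split $M=\Phi S$. The argument for $M'=\Psi S$ is symmetric.

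First, a morphism in $\cD_T(F)[u^{-1}]$ which induces an isomorphism on $\cE$ is invertible. Indeed, after multiplying by a power of $u$ it is a morphism in $\cD_T(F)$, whose cone $C$ has $\cE(C)=0$. By (\ref{gysin}), $r_*C$ is then bounded. So $\Hom^m(r^*P,C)=0$ for each perverse $P$ and $m\gg0$. The objects $r^*P$ generate $\cD_T(F)$, so a power of $u$ annihilates $C$, as required.

Apply this to the morphism
\[\tau_{\le j}M\to P_j[-j]\oplus\tau_{>-j}M'\]
given by the projection and by $\rho$. It induces $W_j\to P_j\oplus\cE/W'_{-j}$, which is an isomorphism by (b). Hence, in $\cD_T(F)[u^{-1}]$, the projection has a unique section
\[s_j\colon P_j[-j]\to\tau_{\le j}M\]
whose composite with the map to $\tau_{>-j}M'$ is zero.

Put $P=\bigoplus P_j[-j]$. Call an isomorphism $\sigma\colon P\to M$ in $\cD_T(F)$ a splitting if it induces the identity on perverse cohomology. To see that one exists, suppose that $\tau_{<j}M$ has been split. The connecting morphism $P_j[-j]\to\tau_{<j}M[1]$ is killed by a power of $u$, because $s_j$ exists. But
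\[\Hom^\bullet_{\cD_T(F)}(P_j,P_l)=\Ext^\bullet(P_j,P_l)\otimes K[u]\]
has no torsion. So the connecting morphism vanishes, and $\tau_{\le j}M$ splits.

It remains to choose $\sigma$. Consider the nilpotent algebra
\[\mathfrak n=\bigoplus_{l<j}\ \bigoplus_{m\in\mathbb Z}\Ext^{j-l-2m}(P_j,P_l)\,u^m\]
of endomorphisms of $P$ in $\cD_T(F)[u^{-1}]$. It is the direct sum of the subalgebras $\mathfrak n_+$ and $\mathfrak n_-$ where $m\ge0$ and $m<0$. The splittings form a torsor under $1+\mathfrak n_+$. If $s=\sum s_j\colon P\to M$, then $\sigma^{-1}s\in1+\mathfrak n$ for any splitting $\sigma$.

Every $1+x\in1+\mathfrak n$ has a unique Birkhoff factorization $(1+x_+)(1+x_-)$ with $x_\pm\in\mathfrak n_\pm$: the equation $x_++x_-=x-x_+x_-$ is solved by induction on $j-l$. So there is exactly one splitting with
\[\sigma^{-1}s\in1+\mathfrak n_-.\]
This is the canonical isomorphism. By uniqueness it is compatible with open restriction, direct sums and isomorphisms. Compatibility with a morphism $\phi\colon S_1\to S_2$ follows by considering the automorphism $\left(\begin{smallmatrix}1&0\\ \phi&1\end{smallmatrix}\right)$ of $S_1\oplus S_2$. \qed

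\subsection{Proof of Theorem \ref{HR}}
We recall what we need from \cite{Sa1,Sa2}. Polarizations are preserved by intermediate extension and by restriction to a summand. Up to a sign depending only on the relative dimension, they are preserved and detected by shifted pullback along a smooth surjection. If $p$ is projective with relatively ample class $\eta$, then $\tr Q(\eta^mx,y)$ polarizes the primitive part of $\pH^{-m}(p_*S)$, up to a sign depending only on $m$ \cite[Th\'eor\`eme 5.3.1]{Sa1}. In particular finite pushforward preserves polarizations. Here and below, formulas with elements abbreviate equalities of pairings with values in the dualizing complex $\omega$.

Suppose first that $X$ is linear and $V_+=0$. The reductions in Proposition \ref{repel} preserve polarizations and multiply $h_j$ by a positive number. The summands supported on $F$ give $P_0$, with $h_0=Q$. So we can assume that there are none, that all $n$ weights are $-1$, and that $j<0$.

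Let $q\colon F\times(V\setminus0)\to F\times\PP(V)$ be the quotient map. Then $\ol S=\pH^{-1}(q_*S)$ is a Hodge module of weight $w-1$, and $Q$ descends to a polarization $\ol Q$ of it, up to sign. The isomorphism $\Pi_j\to P_j$ is the composite
\[\Pi_j\subset\pH^{j+1}(p_*\ol S)\to\pH^j(p_*q_*S)\cong\pH^j(i^*S),\]
so it is a morphism of Hodge modules.

The pairing $Q$ induces equivariant pairings
\[B\colon i^*S\otimes i^*S\to i^*\omega_X=\omega_F[2n],\qquad B_0\colon i^!S\otimes i^*S\to i^!\omega_X=\omega_F.\]
The second is the one used to define the form $h_j$. The restriction of $B$ along $i^!S\to i^*S$ is $u^nB_0$, since $u^n$ is the Euler class of $V$. Applying $r_*$ gives pairings on $L$ and $L'$ with values in $\omega_F\otimes K[u]$. For $x,y\in\Pi_j$ we have $u^{-j}x\in L'^{-j}$ and $B_0(u^{-j}x,y)=h_j(x,y)$. Therefore
\[B(u^{-j-1}x,y)=u^{n-1}h_j(x,y).\]
Restriction to $F\times(V\setminus0)$ carries $B$ to the pairing on $N$ induced by $\ol Q$, and the trace for $p$ takes the coefficient of $u^{n-1}$. So, up to signs coming from shifts,
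\[h_j(x,y)=\tr\ol Q(u^{-j-1}x,y).\]
This is Saito's polarization of the primitive part $\Pi_j$.

Now let $V_+$ be arbitrary. The sheaf $\check S$ of Proposition \ref{radon} is a Hodge module of weight $w+d$, polarized by the pairing that $Q$ induces on $R\hat S$. The morphism $\alpha$ and the truncation maps lift to mixed Hodge modules. Hence $z_*P_j(S)$ is a summand of $P_{j-d}(\check S)$ as a Hodge module. Since $\beta$ is dual to $\alpha$, the identifications $P'_{-j}=\D P_j$ for $S$ and for $\check S$ agree on this summand. Thus (\ref{hh}) is an equality of pairings. As $e|_{u=1}>0$, the form $h_j(S)$ is a polarization up to sign.

The sign so obtained depends only on $w$, $j$ and the dimensions of $F$, $V_+$ and $V_-$. Enlarging the representation does not change $h_j$, and any two examples can be placed in representations with the same three dimensions. A non-zero form and its negative cannot both be polarizations. So the sign depends only on $w$ and $j$, and Lemma \ref{local} completes the proof. \qed

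\subsection{Proof of Theorem \ref{real}}\label{realproof}
We can assume that $X=F\times V_-\times V_+$. Let $\cC\subset\mathfrak a$ be the open convex cone, containing $\lambda$, on which the weights of $V_+$ are positive and those of $V_-$ are negative. For the first assertion we can take $K=\C$.

The spectral sequence $\bigoplus P_j\otimes\Lambda\Rightarrow\cH_A(\Phi S)$ maps to the corresponding one for each cocharacter in $\cC$. These maps are jointly injective on the $E_2$ page, and their targets degenerate. So the source degenerates, and each $\cH^m_A(\Phi S)$ embeds in a finite sum of semisimple objects. The same applies to $\Psi$. We can therefore choose isomorphisms
\[\cH_A(\Phi S)\cong\bigoplus P_j\otimes\Lambda,\qquad\cH_A(\Psi S)\cong\bigoplus P'_j\otimes\Lambda.\]
The modules for any torus mapping to $A$ are obtained from these by extension of scalars.

Fix a simple perverse sheaf $I$ on $F$. For the rest of this section and in \S\ref{lemmaproof} we apply $\Hom(I,-)$ to all of these semisimple objects, without changing notation. So $P_j$ and $P'_j$ become vector spaces. The map $\rho$ becomes a matrix with blocks $G_{lj}\colon P_j\to P'_{-l}$. The block $G_{lj}$ is a homogeneous rational function of degree $(l+j)/2$, and is zero if $l+j$ is odd. It is regular on $\cC$, since the Euler class of $V_-\times V_+$ vanishes on $X\setminus F$.

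Let $G_{\le j}$ be the corner of $G$ in which both indices are at most $j$. The equality $\cE=W_j\oplus W'_{-j-1}$ holds at a point of $\cC$ exactly when $G_{\le j}$ is invertible there. By Theorem \ref{main} this is so at all rational points. Moreover $h_j$ is the Schur complement
\[h_j=G_{jj}-G_{j,<j}\,G_{<j}^{-1}\,G_{<j,j},\]
a homogeneous rational function of degree $j$. We must exclude irrational zeros of its determinant. This is done by a monotonicity property, proved in \S\ref{lemmaproof}.

\begin{lemma}\label{monotone}
Suppose that $V_+=0$, and let $\nu,\xi\in\cC$ be rational. Then the eigenvalues of $h_j(\nu)^{-1}\,\partial_\xi h_j(\nu)$ are real and non-positive.
\end{lemma}

Return to arbitrary $V_+$. The sheaf $\check S$ is $A$-equivariant, and it is the same for all cocharacters in $\cC$. The Euler class $e\in\Lambda$ of $V_+^*$ is positive on $\cC$. By (\ref{hh}), and by Lemma \ref{monotone} for $\check S$ and $z_*I$, the conclusion of the lemma holds for $h_j/e$.

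Assume by induction that $G_{<j}$ is invertible on all of $\cC$. Then
\[\delta=|\det(h_j/e)|^2\]
is a smooth function on $\cC$. We have $\partial_\xi\delta(\nu)\le0$ for rational $\nu,\xi\in\cC$, and so by continuity for all $\nu,\xi\in\cC$. Given any $\lambda'\in\cC$, choose a rational $\nu\in\lambda'+\cC$. Then
\[\delta(\lambda')\ge\delta(\nu)>0.\]
Thus $h_j$, and with it $G_{\le j}$, is invertible on $\cC$. This proves the first assertion.

For the second, Theorem \ref{HR} shows that $\epsilon h_j(\lambda)$ is a limit of polarizations. It is non-degenerate, so it is itself a real polarization. \qed

\subsection{Proofs of the corollaries}
\begin{proof}[Proof of Corollary \ref{kirwan}]
Put $H=\bigoplus_j\HH^{\bullet-j}(F,P_j)$. The canonical splitting identifies $\HH^\bullet_T(F,\Phi S)$ with $H[u]$, and hence $\HH^\bullet_T(F,i^*S)[u^{-1}]$ with $H[u,u^{-1}]$. We claim that restriction to $F$ gives a bijection
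\[\HH^\bullet_T(X,S)\to H[u,u^{-1}]\big/u^{-1}H[u^{-1}].\]
The weights of the linear action give closed invariant subvarieties $X_m$ filtering $X$, such that $X^+$ is the disjoint union of the $X_m\setminus X_{m-1}$. Accordingly $H=\bigoplus H_m$, and contraction gives $\HH^\bullet_{T,c}(X_m\setminus X_{m-1},S)=H_m[u]$. This module injects into $H_m[u,u^{-1}]$ on restriction to the fixed points. So the sequence
\[0\to H_m[u]\to\HH^\bullet_T(X_m,S)\to\HH^\bullet_T(X_{m-1},S)\to0\]
is exact, and the claim follows by induction on $m$.

Each $x\in H$ therefore has a unique lift $\tilde x\in\HH^\bullet_T(X,S)$ whose restriction lies in $x+u^{-1}H[u^{-1}]$. By triangularity in the powers of $u$, these lifts identify $H[u]$ with $\HH^\bullet_T(X,S)$ as a $K[u]$-module. Now set $u=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flip}]
Let $J$ be the direct image of $\IC(Y^+)[1]$ on $Y$, and let $\iota\colon F\to Y$ be the inclusion. The part of $Y^+$ over $F$ is $(X^+\setminus F)/T$. Base change, contraction and \cite[Theorem 9.1]{BL} give triangles
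\[r_*i^!S\to r_*\Psi S\to\iota^!J,\qquad r_*\Phi S\to r_*i^*S\to\iota^*J.\]
The transformation $g^!\to g^*$ maps the first to the second.

Let $N\subset\bigoplus_m\pH^m(J)$ be the part supported in $F$. It is the image of $\bigoplus\pH^m(\iota^!J)$ in $\bigoplus\pH^m(\iota^*J)$. Since $-u$ is relatively ample, $N$ satisfies hard Lefschetz about degree $-1$. We have $\cH^m(i^!S)=0$ for $m\le0$, so $L'^m\to\pH^m(\iota^!J)$ is onto for $m<0$. These degrees generate $N$. Hence $N$ is the image of $L'$ in $\cH(i^*S)/L$.

By (\ref{gysin}), the torsion submodule of $\cH(i^*S)$ lies in degrees at most $-2$. No non-zero submodule of $N$ does. So we may divide by the torsion, and we find $N\cong L'/(L\cap L')$ inside $L[u^{-1}]$. By (\ref{lattices}) this is $\bigoplus_{j>0}u^{-j}\Pi_j\otimes K[u]/(u^j)$, which is the assertion.
\end{proof}

\subsection{Proof of Lemma \ref{monotone}}\label{lemmaproof}
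We will realize the derivative of $h_j$ in the cohomology of a family over $\PP^1$.

The input is the following positivity statement. Let $p$ be a morphism of smooth complex projective varieties, $\ol S$ a semisimple perverse sheaf on the source, and $I$ a simple one on the target. Put $N^m=\Hom(I,\pH^m(p_*\ol S))$. For $m\ge0$ there is a sesquilinear pairing $N^m\times N^{-m}\to\C$ such that, for every ample class $\eta$,
\begin{equation}\label{positive}
(\eta^my,y)>0\quad\text{if }0\ne y\in N^{-m}\text{ and }\eta^{m+1}y=0.
\end{equation}
Indeed, semisimple perverse sheaves and their morphisms lift to polarizable pure twistor $D$-modules \cite[Theorem 19.4.1]{Mo}. A polarization of $\ol S$ induces a Hermitian duality on the direct image, which does not involve $\eta$ and which polarizes the $\eta$-primitive parts (\cite[Theorem 6.1.1]{Sab}, \cite[Theorem 18.1.1]{Mo}). Polarizing $I$ as well gives the pairing on multiplicity spaces. By intermediate extension, (\ref{positive}) also applies to a projection $F\times Y\to F$ with $F$ an affine space and $Y$ smooth and projective.

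By homogeneity we may rescale $\nu$ and $\xi$. The reductions in Proposition \ref{repel}, applied to $\nu$, are $A$-equivariant and replace $A$ by a finite quotient. So we can assume that $\nu$ and $\xi$ are cocharacters acting on $V=V_-$ with weights $-1,\dots,-1$ and $-b_1,\dots,-b_n$, where $b_s>0$. Summands of $S$ supported on $F$ contribute only the constant map $h_0$. We discard them, and assume that $j<0$.

Let $(t_1,t_2)\in T^2$ act on $V$ by $\nu(t_1)\xi(t_2)^{-1}$ and on $\A^2$ by $t_2^{-1}$. Write $H^\bullet(BT^2)=\C[u,v]$, where $u$ and $v$ are the Euler classes of $t_1^{-1}$ and $t_2^{-1}$. The quotient
\[Y=\big((V\setminus0)\times(\A^2\setminus0)\big)/T^2\]
is the bundle of lines in $\bigoplus\mathcal O(-b_s)$ over $\PP^1$. On it $u=c_1(\mathcal O_Y(1))$, and $v$ is the class of a fibre. Since all $b_s$ are positive, $\eta=u+tv$ is ample for every integer $t\ge0$. The complex $S\boxtimes\C$ descends to a semisimple perverse sheaf $\ol S$ on $F\times Y$. Define $N$ as above, using the projection to $F$.

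Put $\Gamma=\C[u,v]/(v^2)$. A homogeneous rational function $\varphi$ of degree $m$ on $\mathfrak a$, regular at $\nu$, has an image
\[\varphi(u\nu-v\xi)=u^m\varphi(\nu)-u^{m-1}v\,\partial_\xi\varphi(\nu)\]
in $\Gamma[u^{-1}]$. Note that every homogeneous element of $\Gamma[u^{-1}]$ of positive degree lies in $\Gamma$.

Multiplying a space by $\A^2\setminus0$ reduces free equivariant cohomology modulo $v^2$. So the triangle used in Proposition \ref{repel} now gives an exact sequence
\[\bigoplus P'_l\otimes\Gamma\to\bigoplus P_l\otimes\Gamma\to N.\]
After $u$ is inverted, the first map has inverse $\rho=G(u\nu-v\xi)$. Thus an element $y$ of the middle term vanishes in $N$ exactly when $\rho y$ contains no negative power of $u$.

Let $0\ne x\in P_j$ satisfy $\partial_\xi h_j(\nu)x=c\,h_j(\nu)x$. Put
\[y=x-\big(G_{<j}^{-1}G_{<j,j}\big)(u\nu-v\xi)\,x.\]
For $l<j$, the component of $y$ in $P_l$ has degree $(j-l)/2>0$. So $y$ lies in $\bigoplus P_l\otimes\Gamma$ and defines an element of $N^j$. The component of $\rho y$ in $P'_{-l}$ vanishes for $l<j$, and it has degree greater than $j$ for $l>j$. For $l=j$ it is
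\[(u^j-c\,u^{j-1}v)\,h_j(\nu)x.\]
Since $j<0$, it follows that $y\ne0$ in $N$ and that $\eta^{1-j}y=0$ in $N$. Also $\eta^{-j}=u^{-j}-jt\,u^{-j-1}v$. Comparing polar parts gives
\[\eta^{-j}y=(-jt-c)\,u^{-j-1}v\,y\quad\text{in }N.\]

Let $\gamma=(u^{-j-1}vy,y)$. By (\ref{positive}), $(-jt-c)\gamma>0$ for all integers $t\ge0$. Subtracting two of these numbers shows that $\gamma$ is real, and taking $t$ large shows that $\gamma>0$. Taking $t=0$ now shows that $c$ is real and negative. \qed

\end{document}
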